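\documentclass{article}

\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{{\mathbb{R}}}
\def\E{{\mathbb{E}}}
\def\Bits{{\mathtt{BITS}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Implicit Dual Certificates and\\ the Bit Cost of First-Order Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many bits of first-order information are needed to solve a convex problem in $d$ variables. Each bit may answer any yes/no question about the function value, subgradient, or separating hyperplane at one point. Basu, Jiang, Kerger, and Molinaro proved a lower bound of roughly $d^{8/7}$ and conjectured that the truth is quadratic in $d$. We prove this conjecture and find the exact order. When the accuracy and the inner radius of the feasible region both equal $\varepsilon\leq d^{-4}$, deterministic methods need $\Theta(d^2\log d\,\log(1/\varepsilon))$ bits. At polynomially small accuracy, $\Omega(d^2\log(1/\varepsilon))$ bits remain necessary without constraints, with randomization, and however the oracle selects its subgradients. The latter bound rests on the fact that an accurate primal output implicitly specifies an affine dual certificate.
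\end{abstract}

\section{Introduction}
We study convex problems of the form
\begin{equation}\label{eq:problem}
    f_\star=\min_{x\in C} f(x),\qquad C\subseteq[-1,1]^d,
\end{equation}
where $f$ is Lipschitz and $C$ contains a cube of half-side $\rho$. A method must return a feasible point with objective gap at most $\varepsilon$. Classically, this takes $\Theta(d\log(1/(\rho\varepsilon)))$ calls to an oracle returning function values, subgradients, and separating hyperplanes~\cite{NY}.

Each such call returns a vector of real numbers, so counting calls does not measure how much information a method uses. Basu~\cite{Basu} asked what happens when one counts bits instead. Basu, Jiang, Kerger, and Molinaro~\cite{BJKM} formalized the question with the \emph{general binary oracle}: the method picks a point and asks an arbitrary yes/no question about the first-order information there. Writing $\Bits(d,\rho,\varepsilon)$ for the resulting deterministic complexity, they showed
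\begin{equation*}
    \widetilde\Omega\left(\max\left\{d^{8/7},\ d\log\tfrac{1}{\rho\varepsilon}\right\}\right)\ \leq\ \Bits(d,\rho,\varepsilon)\ \leq\ O\left(d^2\log^2\tfrac{d}{\rho\varepsilon}\right)
\end{equation*}
at high accuracy. They conjectured that the correct dependence on $d$ is quadratic.

We settle this conjecture and improve both sides. For all large $d$, $\varepsilon\leq d^{-40}$, and $\rho\leq d^{-4}$,
\begin{equation*}
    \underbrace{d^2\log\tfrac1\varepsilon}_{\text{Theorem~\ref{thm:random}}}
    +\underbrace{d^2\log d\,\log\tfrac1\rho}_{\text{Theorem~\ref{thm:det}}}
    \ \lesssim\ \Bits(d,\rho,\varepsilon)\ \lesssim\
    \underbrace{d^2\log d\,\log\tfrac{1}{\rho\varepsilon}}_{\text{Theorem~\ref{thm:upper}}},
\end{equation*}
where $\lesssim$ hides absolute constants. Each lower bound needs only the assumption on its own parameter. In particular,
\begin{equation}\label{eq:headline}
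    \Bits(d,\varepsilon,\varepsilon)=\Theta\left(d^2\log d\,\log\tfrac1\varepsilon\right)\qquad\text{for all }\varepsilon\leq d^{-4}.
\end{equation}
Thus each classical oracle call is worth $\Theta(d\log d)$ bits, however small $\varepsilon$ is. The first lower bound also holds for unconstrained problems and randomized methods, under every rule for selecting subgradients. In those settings our bounds leave a gap of a factor $\log d$, which we do not close.

Our starting point is an idea of Grimmer and Wang~\cite{GW}. By optimizing over all placements of the minimizer consistent with what a method has observed, they showed that a guarantee on the objective gap carries a dual certificate with it. The certificate is a convex combination $\alpha$ of observed affine minorants. The guarantee then holds with an extra term $\sigma\|x_0-\frac{1}{2\sigma}\nabla\alpha-x_\star\|^2$ for some $\sigma$, tying the minimizer $x_\star$ to the initial point $x_0$ and the slope of $\alpha$.

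They use this to strengthen upper bounds. We use it to prove a lower bound: a method that cannot avoid producing a certificate must pay for one. On our hard instances, an accurate output spells out both the weights and the slope of a certificate combining about $d/2$ hidden affine pieces. Each query essentially sees one piece, and every piece must be learned to $\Omega(d\log(1/\varepsilon))$ bits.

{\bf Outline.} Section~\ref{sec:review} states the oracle model and two standard geometric facts. Section~\ref{sec:certificate} extracts a dual certificate from any accurate output, and Section~\ref{sec:random} turns it into the randomized lower bound. Section~\ref{sec:det} gains a factor $\log d$ against deterministic methods by placing the solution after seeing their queries. Section~\ref{sec:upper} gives a matching method.

\subsection{Related Work}
The closest result is due to Basu, Kerger, and Molinaro~\cite{BKM}. They proved quadratic lower bounds for constrained problems when queries are restricted to coordinate bits or to signs of inner products. Our bounds allow arbitrary queries, so they also apply to those two oracles.

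For arbitrary queries, earlier bounds come from memory--query tradeoffs, since a method using $N$ binary queries needs only about $N$ bits of memory. The exponent $8/7$ in~\cite{BJKM} was derived in this way from Marsden, Sharan, Sidford, and Valiant~\cite{MSSV}. Later tradeoffs~\cite{BZJ,CP,Blanchard} are stronger. For deterministic feasibility problems, Blanchard's~\cite{Blanchard} covers memory $d^{2-\delta}$ for any fixed $\delta>0$. This route cannot give~\eqref{eq:headline}, because cutting-plane methods can be run in $O(d^2\log(1/\varepsilon))$ memory.

Kerger~\cite{Kerger} recently proved a near-quadratic lower bound for methods that see exact function values. We share his general plan of keeping a product of uncertainty sets, one for each piece of a max-affine function. The oracles are incomparable, since ours can read any bit of a subgradient. Lower bounds for quantized gradients are also known for stochastic oracles~\cite{ACMT}, where the difficulty comes from noise. Our oracle is exact.

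On the algorithmic side, Tsitsiklis and Luo~\cite{TL} quantized the center-of-gravity method for two-party optimization. Rounding each cut in isotropic coordinates, as we do in Section~\ref{sec:upper}, is an idea of Vempala, Wang, and Woodruff~\cite{VWW}. Certificates of accuracy for cutting-plane methods were developed by Nemirovski, Onn, and Rothblum~\cite{NOR}. Our upper bound is a short combination of these ideas, and the lower bounds are our main contribution.

\section{A Review of Binary First-Order Oracles}\label{sec:review}
We use the model of~\cite{BJKM} without integer variables, scaling the box and the Lipschitz constant to one. Let $\rho,\varepsilon\in(0,1]$. An \emph{instance} is a pair $(f,C)$. The function $f\colon\R^d\to\R$ is convex and is $1$-Lipschitz in $\|\cdot\|_\infty$ on $[-1,1]^d$. The set $C\subseteq[-1,1]^d$ is closed and convex, and it is either empty or contains an axis-parallel cube of half-side $\rho$. The instance is \emph{unconstrained} if $C=[-1,1]^d$. A method \emph{succeeds} if it outputs $\hat x\in C$ with $f(\hat x)-f_\star\leq\varepsilon$, or correctly reports that $C$ is empty.

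A \emph{chart} assigns to each instance and each $z\in[-1,1]^d$ a subgradient $g(z)\in\partial f(z)$ and a vector $s(z)$. If $z\in C$, then $s(z)=0$. Otherwise $s(z)$ is a unit vector that \emph{separates} $z$ from $C$, meaning
\begin{equation*}
    \langle s(z),x-z\rangle<0\qquad\forall x\in C.
\end{equation*}
A \emph{binary query} consists of a point $z\in[-1,1]^d$ and a $\{0,1\}$-valued function $h$, which we take to be Borel. The answer is $h$ applied to one of $f(z)$, $g(z)$, or $s(z)$. Our lower bounds hold even if $h$ sees all three. Methods are adaptive, know the chart, and have unlimited computation.

For a given chart, consider the least $N$ such that some deterministic method succeeds on every instance within $N$ queries. We define $\Bits(d,\rho,\varepsilon)$ as the maximum of this number over charts. As in~\cite{BJKM}, upper bounds must therefore hold for every chart, and lower bounds for some chart.

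Throughout, $\|\cdot\|$ is the Euclidean norm, $e_j$ are the standard basis vectors, and $c>0$ is an absolute constant that may change between statements. ``Large $d$'' means $d$ above an absolute constant, which we do not optimize. We need two classical facts. The first combines Urysohn's inequality with Gaussian concentration.

\begin{theorem}[See~\cite{AGM}]\label{thm:urysohn}
Let $V$ be a Borel subset of the ball of radius $\zeta$ about $0$ in $\R^n$, occupying a fraction $p>0$ of its volume. Let $G$ be a standard Gaussian vector and $W=\sup_{v\in V}\langle v,G\rangle$. Then $\E W\geq\zeta p^{1/n}\sqrt{2n/\pi}$, and $\Pr[W\leq\E W-t]\leq e^{-t^2/(2\zeta^2)}$ for all $t\geq0$.
\end{theorem}

The second combines the bound on the radius of an isotropic body~\cite{KLS}, Gr\"unbaum's inequality~\cite{Grunbaum}, and the fact that a log-concave density on $\R$ with unit variance is at most one~\cite{LV}.

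\begin{theorem}\label{thm:isotropic}
Let $K\subseteq\R^d$ be a convex body with centroid $z$ and covariance matrix $A^2$, where $A\succ0$. Then $\|A^{-1}(x-z)\|\leq d+1$ for all $x\in K$. For every unit vector $\theta$ and $t\geq0$, the points with $\langle\theta,A^{-1}(x-z)\rangle>t$ occupy at least a fraction $1/e-t$ of $K$.
\end{theorem}

\section{The Dual Certificate in an Accurate Output}\label{sec:certificate}
Let $k=\lfloor d/2\rfloor$ and $\beta=d^{-2}$. Write $x=(u,y)\in\R^k\times\R^k$, suppressing the last coordinate when $d$ is odd. For $B=(b_1,\dots,b_k)$ with each $b_i\in[0,\beta)^k$, define
\begin{equation}\label{eq:family}
    F_B(x)=\max_{i=1,\dots,k}\ell_i(x)+\frac12\|x\|^2,\qquad \ell_i(x)=u_i+\langle b_i,w(x)\rangle,\qquad w(x)=y+2e_1.
\end{equation}
The shift ensures that $w(x)\neq0$ on $[-1,1]^d$. On this box, the subgradients of $F_B$ have $\ell_1$ norm at most $1+k\beta+d\leq2d$. So $f=F_B/(2d)$ defines an unconstrained instance.

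This family is designed so that the $u$-part of the minimizer lists the weights of the dual certificate, while the $y$-part gives the combination of the $b_i$ with those weights. An accurate output therefore asserts a linear relation involving every hidden vector.

\begin{lemma}\label{lem:certificate}
Let $d\geq5$ and $0<\gamma\leq1/(4k)$. The minimizer $x_\star$ of $F_B$ lies in $[-1,1]^d$. Any $\hat x=(\hat u,\hat y)$ with $F_B(\hat x)-F_B(x_\star)\leq\gamma^2/2$ satisfies
\begin{equation}\label{eq:relation}
    \Big\|\hat y-\sum_{i=1}^k\hat u_ib_i\Big\|\leq2\gamma\qquad\text{and}\qquad|\hat u_i|\geq\frac1{4k}\quad\forall i.
\end{equation}
\end{lemma}
\begin{proof}
Optimality gives nonnegative weights $a_i$, summing to one and supported on the pieces active at $x_\star$, such that $\alpha=\sum_ia_i\ell_i$ has $x_\star=-\nabla\alpha$. Explicitly, $u_\star=-a$ and $y_\star=-\sum_ia_ib_i$, so $x_\star$ lies in the box. Completing the square,
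\begin{equation*}
    F_B(\hat x)\geq\alpha(\hat x)+\frac12\|\hat x\|^2=F_B(x_\star)+\frac12\|\hat x+\nabla\alpha\|^2.
\end{equation*}
Hence $\|\hat x-x_\star\|\leq\gamma$. Since $y_\star=\sum_i(u_\star)_ib_i$ and $B$ has Frobenius norm at most $k\beta\leq1$, the first claim of~\eqref{eq:relation} follows.

For the second, note that $\|w(x_\star)\|\leq3$ and $\|b_i-b_j\|\leq\beta\sqrt k$. Choose $j$ with $a_j\geq1/k$. This piece is active, so $\ell_i(x_\star)\leq\ell_j(x_\star)$ for every $i$. Rearranging gives $a_i\geq a_j-3\beta\sqrt k\geq1/(2k)$. Thus $|\hat u_i|\geq1/(2k)-\gamma\geq1/(4k)$.
\end{proof}

In particular, once the output and all but one of the vectors $b_i$ are fixed, accuracy confines the remaining vector to a ball of radius $8k\gamma$.

\section{A Quadratic Lower Bound for Randomized Methods}\label{sec:random}
Draw $B$ uniformly at random, and fix a deterministic method making exactly $N$ queries. A transcript $\tau\in\{0,1\}^N$ determines the query points $z_1,\dots,z_N$, the questions, and the output. Call $B$ \emph{generic} if the values $\ell_1(z),\dots,\ell_k(z)$ are distinct at each of the finitely many points $z$ that the method can query. Since $w(z)\neq0$, almost every $B$ is generic.

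For generic $B$, the function $F_B$ is differentiable at every query point, so the chart is irrelevant. The answer to query $t$ depends on $B$ only through the maximizing index $i_t$ and the vector $b_{i_t}$.

We would like the instances consistent with a transcript to form a product set, but the indices $i_t$ couple the pieces. Revealing them would cost $\log k$ bits per query and weaken the bound by that factor. Instead we reveal each $b_i$ coarsely, which determines the indices except at near-ties. We then show that a method cannot afford many independent near-ties.

\subsection{Near-Ties Are Rare}
Fix an integer $q\geq2$, and partition $[0,\beta)^k$ into half-open cubes of side $\delta=\beta/q$, called \emph{cells}. For the analysis only, we run the following procedure alongside the method. It maintains subspaces $X_1,\dots,X_k\subseteq\R^k$, initially $\{0\}$. At query $t$, write $z_t=(u,y)$ and $w=w(z_t)$, and set
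\begin{equation*}
    I_i=\{u_i+\langle b,w\rangle\mid b\text{ lies in the cell of }b_i,\ \ b-b_i\perp X_i\}.
\end{equation*}
This is an interval containing $\ell_i(z_t)$, of length at most $\sqrt k\,\delta\dist(w,X_i)$. While two of these intervals intersect, take the first such pair $i<j$, \emph{record} the triple $(t,i,j)$, enlarge both $X_i$ and $X_j$ by adding $w$ to their spans, and recompute the intervals.

Suppose $B$ is generic. If $w\in X_i\cap X_j$, then $I_i$ and $I_j$ are distinct single points. So every record enlarges a subspace, and the loop ends with pairwise disjoint intervals. These determine $i_t$. Let $\pi$ be the list of all records, and call $(\tau,\pi)$ the \emph{label} of $B$. The label determines the subspaces at every step.

\begin{lemma}\label{lem:ties}
For $1\leq r\leq k^2$, the probability that $\pi$ has at least $r$ records is at most
\begin{equation*}
    2^N\left(Nk^2d^{3/2}/q\right)^r.
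\end{equation*}
\end{lemma}
\begin{proof}
Fix the transcript and the first $r$ records, in one of at most $2^N(Nk^2)^r$ ways. Suppose the $n$th record is $(t,i,j)$, and let $w=w(z_t)$. Let $\phi_n\in(\R^k)^k$ have $w$ in block $i$, $-w$ in block $j$, and zeros elsewhere. Using the subspaces just before this record, set
\begin{equation*}
    \kappa_n=\left(\dist(w,X_i)^2+\dist(w,X_j)^2\right)^{1/2}>0.
\end{equation*}
Since $I_i$ and $I_j$ intersect, $|\ell_i(z_t)-\ell_j(z_t)|\leq\sqrt{2k}\,\delta\kappa_n$. So $\langle\phi_n,B\rangle$ lies in a fixed interval of length $2\sqrt{2k}\,\delta\kappa_n$.

The vectors $\phi_1,\dots,\phi_{n-1}$ lie in $X_1\times\dots\times X_k$, and $\phi_n$ is at distance $\kappa_n$ from that subspace. Hence the matrix $\Phi$ with rows $\phi_1,\dots,\phi_r$ has $\det(\Phi\Phi^\top)^{1/2}\geq\prod_n\kappa_n$. By the Cauchy--Binet formula, some $r\times r$ minor of $\Phi$ has absolute value at least $k^{-r}\prod_n\kappa_n$. Condition on the entries of $B$ outside the columns of this minor. The $r$ interval constraints then hold with probability at most
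\begin{equation*}
    \frac{\prod_n2\sqrt{2k}\,\delta\kappa_n}{\beta^rk^{-r}\prod_n\kappa_n}=\left(\frac{(2k)^{3/2}}{q}\right)^r\leq\left(\frac{d^{3/2}}q\right)^r.
\end{equation*}
A union bound completes the proof.
\end{proof}

\subsection{The Cost of Specifying the Certificate}
Fix a label, and let $X_1,\dots,X_k$ be its final subspaces. A \emph{fiber} is a set $U_1\times\dots\times U_k$ in which each $U_i$ is the intersection of a cell with a translate of $X_i^\perp$. Within a fiber, the pieces decouple.

\begin{lemma}\label{lem:product}
For each label and each of its fibers, there are Borel sets $S_i\subseteq U_i$ such that a generic instance in the fiber has this label if and only if it lies in $S_1\times\dots\times S_k$.
\end{lemma}
\begin{proof}
If no generic instance in the fiber has the label, take the $S_i$ empty. Otherwise fix such an instance $B$, with maximizing indices $i_t$. Let $S_i$ consist of those $b\in U_i$ for which the pair $(i,b)$ yields the answer $\tau_t$ at every $t$ with $i_t=i$.

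Let $B'$ be generic and in the same fiber, and suppose the two runs have the same answers and records before query $t$. Then they make the same query. The procedure uses only the cells and the projections onto subspaces of the final $X_i$, on which $B$ and $B'$ agree. So it produces the same records and intervals at query $t$, and hence the same index $i_t$. The answers then agree exactly when $(i_t,b'_{i_t})$ yields $\tau_t$. Induction on $t$ proves the claim.
\end{proof}

Lemma~\ref{lem:certificate} lets a method succeed on such a product only if every factor is tiny. Products of tiny factors cover too little of the space.

\begin{theorem}\label{thm:random}
Let $d$ be large and $\varepsilon\leq d^{-40}$, and fix any chart. Every randomized method making at most $c\,d^2\log(1/\varepsilon)$ binary queries succeeds with probability at most $2^{-d/5}$ on some unconstrained instance.
\end{theorem}
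\begin{proof}
By averaging over the method's random choices, it suffices to bound the success probability of a deterministic method on $f=F_B/(2d)$ with $B$ uniform. Set
\begin{equation*}
    q=\lfloor\varepsilon^{-1/5}\rfloor\geq d^8,\qquad N=\left\lfloor\frac{k^2\log_2q}{100}\right\rfloor,\qquad r=\left\lceil\frac{k^2}8\right\rceil,\qquad\gamma=2\sqrt{d\varepsilon}.
\end{equation*}
Then $N\geq c\,d^2\log(1/\varepsilon)$, and success implies~\eqref{eq:relation}. Since $\log_2q\leq9q^{1/16}$, we have $Nk^2d^{3/2}\leq d^{11/2}q^{1/16}\leq q^{3/4}$. We divide the instances into three groups.

First, by Lemma~\ref{lem:ties}, the instances with at least $r$ records have probability at most
\begin{equation*}
    q^{k^2/100}\,q^{-r/4}\leq q^{-k^2/50}.
\end{equation*}

Now fix a label with fewer than $r$ records, and let $r_i=\dim X_i$. Call $i$ \emph{free} if $r_i\leq k/2$. Since $\sum_ir_i\leq2(r-1)<k^2/4$, at least $k/2$ indices are free. Call a fiber \emph{thin} if
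\begin{equation*}
    \vol_{k-r_i}(S_i)\leq(\delta/q)^{k-r_i}\qquad\text{for every free }i.
\end{equation*}

Second, consider the instances with this label that lie in thin fibers. Fix the $k$ cells and integrate over the projections of the $b_i$ onto the $X_i$. The projection of a cell onto $X_i$ has diameter at most $\sqrt k\,\delta$, so its volume is at most $(\sqrt k\,\delta)^{r_i}$. A free index therefore contributes a factor of at most
\begin{equation*}
    (\sqrt k\,\delta)^{r_i}(\delta/q)^{k-r_i}\leq\delta^k(\sqrt k/q)^{k/2}.
\end{equation*}
Any other index contributes at most the cell volume $\delta^k$. Summing over cells, these instances have probability at most $(\sqrt k/q)^{k^2/4}\leq q^{-15k^2/64}$. There are at most $2^N(Nk^2)^{r-1}\leq q^{k^2/100+3k^2/32}$ labels with fewer than $r$ records. Over all of them, thin fibers account for probability at most $q^{-k^2/8}$.

Third, consider a fiber that is not thin, and choose a free $i$ with $\vol_{k-r_i}(S_i)>(\delta/q)^{k-r_i}$. The label fixes the output. By~\eqref{eq:relation}, given the other vectors, success confines $b_i$ to a ball of radius $8k\gamma$. For large $d$,
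\begin{equation*}
    32k\gamma\leq32d^{3/2}q^{-5/2}\leq32d^{-5/2}q^{-2}\leq d^{-2}q^{-2}=\delta/q.
\end{equation*}
So this ball meets $S_i$ in volume at most $(16k\gamma)^{k-r_i}\leq2^{-k/2}\vol_{k-r_i}(S_i)$. The method thus succeeds on at most a fraction $2^{-k/2}$ of $S_1\times\dots\times S_k$. By Lemma~\ref{lem:product} and Fubini's theorem, successes in this group have total probability at most $2^{-k/2}$.

Altogether, the success probability is at most $q^{-k^2/50}+q^{-k^2/8}+2^{-k/2}\leq2^{-d/5}$.
\end{proof}

The proof uses $F_B$ only at points of differentiability. So the bound is a property of the functions themselves, and no helpful choice of subgradients can avoid it.

\section{A Sharp Lower Bound for Deterministic Methods}\label{sec:det}
A deterministic method must be correct for every placement of the solution consistent with its transcript. We now exploit this on feasibility problems, where $f=0$.

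The idea is that a separating vector known to only $c\,d\log d$ bits can still be tilted noticeably in a typical direction. One small displacement of the solution lets the adversary tilt all such vectors out of the way at once. Only the vectors that the method has read more precisely force the candidate region to shrink.

\subsection{A Resisting Oracle for One Phase}
Each separating vector will have a sparse part and an uncertain part. We take the supports of the sparse parts from a standard random expander, so that a small number of them can always be satisfied together.

\begin{lemma}\label{lem:expander}
For large $k$, there are $48$-element sets $\Gamma_1,\dots,\Gamma_{k^2}\subseteq\{1,\dots,\lfloor k/2\rfloor\}$ such that any collection of at most $k^{3/4}$ of them have pairwise disjoint $36$-element subsets.
\end{lemma}
\begin{proof}
Take $48$ disjoint groups of size $\lfloor k/96\rfloor\geq k/100$. Form each $\Gamma_t$ by choosing one uniform element from each group, independently. Fix $j\leq k^{3/4}$ of the sets and expose their $48j$ choices in order. Each choice repeats an earlier one with conditional probability at most $100k^{-1/4}$. So their union has fewer than $36j$ elements with probability at most $2^{48j}(100k^{-1/4})^{12j}$.

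There are at most $k^{2j}$ such collections, and $\sum_{j\geq1}(2^{48}100^{12}/k)^j<1$ for large $k$. Hence some outcome has all of these unions large. Hall's theorem, applied to $36$ copies of each set in a collection, gives the disjoint subsets.
\end{proof}

Say that an axis-parallel cube $Q\subseteq[-1,1]^d$ is \emph{available} if every point queried so far has been assigned a unit vector that separates it from $Q$ and agrees with all answers given at that point. Initially, $[-1,1]^d$ is available.

\begin{lemma}\label{lem:phase}
Let $d$ be large, and suppose a cube $Q$ of side $L$ is available. Then an adversary can answer $c\,d^2\log^2d$ further queries so that afterwards a cube $Q'\subseteq Q$ of side $L/d^3$ is available.
\end{lemma}
\begin{proof}
As before, let $k=\lfloor d/2\rfloor$ and write $x=(u,y)\in\R^k\times\R^k$. If $d$ is odd, all new separating vectors have last coordinate zero. Set
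\begin{equation*}
    H=\lfloor k^{3/4}\rfloor,\qquad T=\left\lfloor\frac{(k-1)\log_2k}{12}\right\rfloor.
\end{equation*}
The adversary plays $\lfloor\log_4k\rfloor$ \emph{stages}. Each stage has $\lfloor k^{1/4}/72\rfloor$ \emph{rounds}, and each round has $HT\leq k^2$ queries. The total number of queries is between $c\,d^2\log^2d$ and $k^3$.

The adversary maintains a scale $\lambda$, intervals $J_1,\dots,J_k$ for the coordinates of $u$, and a point $\bar y\in\R^k$. Initially $\lambda=L/d$, every $J_j$ has length $\lambda$, and the midpoints of the $J_j$ and the point $\bar y$ are given by the center of $Q$. A coordinate is \emph{fresh} if its interval has length $\lambda$. Each round will shrink at most $36H$ intervals, so at least $k/2$ coordinates are always fresh. At the end of a stage, every interval that is still fresh is shrunk to length $\lambda/4$, and $\lambda$ is divided by $4$.

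\emph{Answering queries.} At the start of a round, identify the ground set of Lemma~\ref{lem:expander} with a set of fresh coordinates. Queries at points that already have an assigned vector are answered using that vector. Suppose $z=(u^z,y^z)$ is the $t$th new point of the round. For $j\in\Gamma_t$, let $\mu_j$ be the midpoint of $J_j$, and choose $\sigma_j\in\{-1,1\}$ with $\sigma_j(u_j^z-\mu_j)\geq0$. Then
\begin{equation}\label{eq:coordinate}
    \sigma_j(u_j-u_j^z)\leq\sigma_j(u_j-\mu_j)\leq\lambda/2\qquad\forall u_j\in J_j.
\end{equation}
Set $p_z=\sum_{j\in\Gamma_t}\sigma_je_j$. Let $V_z$ be a $(k-1)$-dimensional ball of radius $k^{-1/3}$ about $0$ in $\R^k$, orthogonal to $y^z-\bar y$. The candidates for $s(z)$ are the normalizations of the vectors $(p_z,v)$ with $v\in V_z$. Each query at $z$ splits $V_z$ in two. The adversary gives the answer of a part with at least half the volume, and keeps only that part.

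\emph{Ending a round.} Call a new point \emph{heavy} if it was queried more than $T$ times, and \emph{light} otherwise. There are at most $H$ heavy points, so Lemma~\ref{lem:expander} gives each of them $36$ coordinates of its own. For each such coordinate, shrink $J_j$ to the quarter on which $\sigma_j(u_j-\mu_j)\leq-\lambda/4$. By~\eqref{eq:coordinate}, every $u\in\prod_jJ_j$ now satisfies
\begin{equation}\label{eq:sparse}
    \langle p_z,u-u^z\rangle\leq\begin{cases}-36\lambda/4+12\lambda/2=-3\lambda&\text{if $z$ is heavy,}\\ 48\lambda/2=24\lambda&\text{if $z$ is light.}\end{cases}
\end{equation}
For each heavy $z$, fix any $v_z\in V_z$. We claim there is a displacement $\xi\in\R^k$ such that:
\begin{enumerate}
    \item[(i)] $\|\xi\|_\infty\leq k^{1/12}\lambda$;
    \item[(ii)] $|\langle v_z,\xi\rangle|\leq k^{-1/4}\lambda$ for every $v_z$ fixed so far in this construction;
    \item[(iii)] every light point $z$ of this round has some $v\in V_z$ with $\langle v,\xi\rangle\leq-27\lambda$.
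\end{enumerate}
To see this, take $\xi=-\lambda G$ with $G$ standard Gaussian. Since $\|v_z\|\leq k^{-1/3}$, each inequality in (i) and (ii) fails with probability at most $2e^{-k^{1/6}/2}$. For light $z$, the set $V_z$ retains a fraction at least $2^{-T}\geq k^{-(k-1)/12}$ of its ball. By Theorem~\ref{thm:urysohn},
\begin{equation*}
    \E\sup_{v\in V_z}\langle v,G\rangle\geq k^{-1/3}\,k^{-1/12}\,\frac{\sqrt k}2=\frac{k^{1/12}}2\geq29.
\end{equation*}
So this supremum exceeds $28$ except with probability $e^{-k^{2/3}/2}$. A union bound over the $O(k^3)$ events proves the claim.

Fix such a $\xi$, choose $v_z$ for each light point as in (iii), and replace $\bar y$ by $\bar y+\xi$. Assign to each new point $z$ the normalization of $(p_z,v_z)$. It agrees with all answers given at $z$.

\emph{The final cube.} After the last stage, $\lambda\geq L/d^2$. Let $Q'$ be a cube of side $L/d^3$ whose $u$-part lies in $\prod_jJ_j$ and whose $y$-part is centered at $\bar y$. If $d$ is odd, center its last coordinate as in $Q$. By (i), each coordinate of $\bar y$ has moved by at most $k^{1/3}L/d\leq L/4$. So $Q'\subseteq Q$, and the vectors assigned before this construction still separate.

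Consider a point $z$ that first appeared at scale $\lambda$, when $\bar y$ had the value $\bar y_z$. Since $v_z\perp y^z-\bar y_z$, every $x=(u,y)\in Q'$ has
\begin{equation*}
    \langle(p_z,v_z),x-z\rangle=\langle p_z,u-u^z\rangle+\langle v_z,\bar y-\bar y_z\rangle+\langle v_z,y-\bar y\rangle.
\end{equation*}
The last term is at most $\sqrt k\,L/d^3\leq\lambda$. By (ii), the displacements chosen after $v_z$ was fixed contribute at most $\frac1{72}(\lambda+\lambda/4+\cdots)\leq\lambda$ to the middle term. If $z$ is heavy, these are all of the displacements. If $z$ is light, the displacement of its own round contributes at most $-27\lambda$ in addition. In both cases,~\eqref{eq:sparse} bounds the total by $-3\lambda+\lambda+\lambda<0$. Hence $Q'$ is available.
\end{proof}

\subsection{From Phases to a Fixed Chart}
It remains to iterate Lemma~\ref{lem:phase} and to realize its answers by one chart that does not depend on the method.

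\begin{theorem}\label{thm:det}
Let $d$ be large and $\rho\leq d^{-4}$. There is a chart for which every deterministic method needs at least $c\,d^2\log d\,\log(1/\rho)$ binary queries, even when $f=0$ and $C$ is a cube.
\end{theorem}
\begin{proof}
A \emph{table} is a finite set of points with a unit vector assigned to each. The set of tables has the cardinality of $\R$, so there is an injection $\iota$ from tables into $[\rho,3\rho/2]$. Suppose $C$ is a cube of half-side $\iota(\mathcal T)$ and each vector in the table $\mathcal T$ separates its point from $C$. At these points, let the chart return the vectors of $\mathcal T$. Make any valid choices in all other cases.

Given a deterministic method, apply Lemma~\ref{lem:phase} successively
\begin{equation*}
    P=\left\lfloor\frac{\log(1/(4\rho))}{3\log d}\right\rfloor\geq1
\end{equation*}
times, adding dummy queries if the method stops early. This answers at least $c\,d^2\log d\,\log(1/\rho)$ queries. It leaves an available cube of side $2d^{-3P}\geq8\rho$ and a table $\mathcal T$ of assigned vectors.

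This cube contains two disjoint cubes of half-side $\iota(\mathcal T)$. Under our chart, both produce exactly the adversary's answers. A method that has stopped by this time gives the same output on both, and so fails on one of them.
\end{proof}

\section{A Matching Cutting-Plane Method}\label{sec:upper}
We match Theorem~\ref{thm:det} with the center-of-gravity method, rounding each cut in isotropic coordinates as in~\cite{VWW}. The precision of a cut then depends only on $d$. A computable primal-dual gap serves as a one-bit stopping test, so no function values are read.

Fix a $\frac1{10(d+1)}$-net of the unit sphere with at most $(20d+21)^d$ points. Start from $K=[-1,1]^d$ and repeat the following steps, where $z$ and $A^2$ are the centroid and covariance matrix of $K$.
\begin{enumerate}
    \item Ask whether $s(z)=0$. If not, let $v=s(z)$ and go to Step 3.
    \item Let $v=g(z)$. Ask whether $\max_{x\in K}\langle v,z-x\rangle\leq\varepsilon$. If so, output $z$.
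    \item Ask for the bits of the index of a net point $\theta$ nearest to $Av/\|Av\|$. Replace $K$ by
    \begin{equation*}
        K\cap\{x\mid\langle\theta,A^{-1}(x-z)\rangle\leq1/5\}.
    \end{equation*}
\end{enumerate}
Let $\nu=\varepsilon/(20(d+1))$. If more than $6d\ln(1/(\nu\rho))$ cuts are made, report that $C$ is empty.

\begin{theorem}\label{thm:upper}
For every $d\geq2$ and every chart, this method succeeds on all instances using $O\big(d^2\log d\,\log(d/(\rho\varepsilon))\big)$ binary queries.
\end{theorem}
\begin{proof}
Each iteration uses $O(d\log d)$ queries, which gives the count. If $C$ is empty, Step 2 is never reached and the report is correct. Otherwise let $x_\star$ be a minimizer of~\eqref{eq:problem}, and let $Z=x_\star+\nu(C-x_\star)\subseteq C$. We show by induction that $Z\subseteq K$.

Fix $x\in Z$ and consider a cut. If $v=s(z)$, then $\langle v,x-z\rangle<0$. If $v=g(z)$, then $z$ is feasible, and
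\begin{equation*}
    \langle v,x-z\rangle\leq f(x)-f(z)\leq f(x)-f_\star\leq2\nu.
\end{equation*}
In this case the test in Step 2 failed, so Theorem~\ref{thm:isotropic} gives $\varepsilon<(d+1)\|Av\|$. In both cases, therefore, $v\neq0$ and $\langle v,x-z\rangle\leq\|Av\|/10$. It follows that
\begin{equation*}
    \langle\theta,A^{-1}(x-z)\rangle\leq\frac{\langle v,x-z\rangle}{\|Av\|}+\frac{\|A^{-1}(x-z)\|}{10(d+1)}\leq\frac15,
\end{equation*}
so $x$ survives the cut.

By Theorem~\ref{thm:isotropic}, each cut removes a fraction at least $1/e-1/5>1/6$ of $K$. Since $\vol(Z)\geq(2\nu\rho)^d$, at most $6d\ln(1/(\nu\rho))$ cuts are made. The method thus stops in Step 2. As $x_\star\in K$, its output satisfies $f(z)-f_\star\leq\langle v,z-x_\star\rangle\leq\varepsilon$.
\end{proof}

Theorems~\ref{thm:det} and~\ref{thm:upper} together determine the deterministic complexity.

\begin{corollary}
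For large $d$, $\rho\leq d^{-4}$, and any $\varepsilon\in[\rho,1]$,
\begin{equation*}
    \Bits(d,\rho,\varepsilon)=\Theta\big(d^2\log d\,\log(1/\rho)\big).
\end{equation*}
\end{corollary}

The same holds whenever $\varepsilon$ is at least a fixed power of $\rho$, with constants depending on that power.

{\bf Compressed Oracle Responses.} Suppose a method sees only a $b$-bit encoding of each oracle response, where the encoder may depend on all earlier encodings. Each call is then $b$ binary queries. By Theorem~\ref{thm:random}, keeping the classical $O(d\log(1/\varepsilon))$ calls requires $b=\Omega(d)$, even with randomization. For deterministic feasibility methods making $O(d\log(1/\rho))$ calls, $b=\Theta(d\log d)$ is both necessary and sufficient.

\section{Conclusion}
Grimmer and Wang~\cite{GW} showed that primal guarantees come with dual certificates at no cost in the convergence rate. When information is counted in bits, such a certificate accounts for a quadratic cost that no method can avoid. This confirms the conjecture of~\cite{BJKM}. Placing the solution after the queries have been made raises the deterministic cost by a factor $\log d$, and a rounded center-of-gravity method attains it.

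We do not know whether that factor is needed by randomized methods, or by deterministic methods on unconstrained problems. Our lower bounds also rely on each bit concerning a single oracle response. They therefore do not apply to the two-party problem of Tsitsiklis and Luo~\cite{TL}, in which a message may depend on an entire function.

\end{document}
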